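\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amssymb,mathtools,hyperref}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\KL}{KL}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Stretched exponential bounds for restricted progressions]{Stretched exponential bounds for restricted polynomial progressions in $\F_p^n$}
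\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For each $k\ge2$ there is $M_k=k+O(\log k)$ such that the following holds for all but $\exp(O(k\log k))$ primes $p$. If $A\subseteq\F_p^n$ contains no progression
\[
x,\ x+y,\ x+y^2,\ \dots,\ x+y^{k-1},\qquad y\in\{0,2,3,\dots,M_k\}^n\setminus\{\vec0\},
\]
with powers taken coordinatewise, then $A$ has density at most $C\exp(-n^c)$, where $C,c>0$ depend on $k$ and $p$. Fragkos, Burgin, Kruzel, Lacey and Stokolosa saved a power of a $k^{O(k)}$-fold iterated logarithm, with $M_k=\exp(O(k\log k))$. Our bound follows from a quasipolynomial counting theorem for distributions without abelian embeddings. Its proof fixes few coordinates, and cancels the remaining low-degree structure of $A$ by reweighting the progressions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Polynomial progressions}
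By a theorem of Bergelson and Leibman \cite{BL}, dense sets of integers contain $x,x+y,\dots,x+y^{k-1}$ with $y\neq0$. In a large prime field, density $p^{-c}$ is already enough. This is due to Bourgain and Chang \cite{BC} for $k=3$ and to Peluse \cite{Pel} in general. Those arguments depend on the size of $p$. Here $p$ is fixed and the dimension grows.

\subsection{Restricted progressions}
Bhangale, Khot, Liu and Minzer \cite{CSP6} proved that a subset of $\F_p^n$ with no three-term arithmetic progression of nonzero difference in $\{0,1\}^n$ has density $O((\log\log\log n)^{-c})$. When more than $(p+1)/2$ digits, including $0$, are allowed, Conlon, Fox and Pham \cite{CFP} obtain exponential decay.

The polynomial problem was studied by Fragkos, Burgin, Kruzel, Lacey and Stokolosa \cite{FBKLS}. Put $Y=\{0,2,3,\dots,M\}$. A \emph{restricted $k$-term polynomial progression} is a tuple
\[
x,\ x+y,\ x+y^2,\ \dots,\ x+y^{k-1},\qquad x\in\F_p^n,\quad y\in Y^n\setminus\{\vec0\},
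\]
where $y^j=(y_1^j,\dots,y_n^j)$. Their Theorem 1.1 takes $M=\exp(O(k\log k))$ and $p\ge\exp\exp(O(k^2\log k))$. It bounds the density of a set without such progressions by $C(\log^{(K)}n)^{-c}$, where the logarithm is iterated $K=k^{O(k)}$ times.

The associated counting problem is the \emph{same-set hitting} problem of H\k{a}z{\l}a, Holenstein and Mossel \cite{HHM}. They solved it for two-term patterns, and for patterns in which each entry has correlation less than one with the others. The latter condition fails here, since $k-1$ points of a progression determine the last one when $k\ge3$. Three-term patterns are treated in \cite{BKLM26,Cos}.

\subsection{Main result}

\begin{theorem}\label{t:main}
There is an absolute constant $C_0$ with the following property. Let $k\ge2$, $M_k=k+\lceil C_0\log k\rceil$ and $Y=\{0,2,3,\dots,M_k\}$. There is a set $\mathcal P_k$ of at most $\exp(O(k\log k))$ primes, each at most $\exp\exp(O(k\log k))$, such that for every prime $p\notin\mathcal P_k$ there are $C,c>0$, depending on $k$ and $p$, for which every $A\subseteq\F_p^n$ with
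\[
\frac{|A|}{p^n}\ge C\exp(-n^c)
\]
contains a restricted $k$-term polynomial progression with $k$ distinct points.
\end{theorem}

The pattern enters the proof through the following notion.

\begin{definition}
Let $\mu$ be a distribution on a product $\Sigma_1\times\dots\times\Sigma_k$ of finite sets, whose marginals have full support. An \emph{abelian embedding} of $\mu$ is a tuple of maps $\sigma_j$ from $\Sigma_j$ to a common abelian group, with $\sum_j\sigma_j(a_j)=0$ on $\supp\mu$. It is \emph{trivial} if all the maps are constant.
\end{definition}

\begin{theorem}\label{t:count}
Let $k\ge2$, and let $\mu$ be a distribution on $\Sigma^k$ with all marginals equal to $\pi$. Suppose that $\mu(a,\dots,a)>0$ for all $a\in\Sigma$, and that $\mu$ has no nontrivial abelian embedding. There is $C=C(\mu)$ such that for every $n$ and every $A\subseteq\Sigma^n$ with $\pi^{\otimes n}(A)=\alpha>0$,
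\[
\Prob_{(x_1,\dots,x_k)\sim\mu^{\otimes n}}(x_1,\dots,x_k\in A)\ge\exp\big(-C\log^C(2/\alpha)\big).
\]
\end{theorem}

\begin{remark}[The conditions on $M_k$ and $p$]
If $M<k$, the progressions have a nontrivial abelian embedding \cite[Remark 3.3]{FBKLS}. Thus $M_k$ is within $O(\log k)$ of the least value to which Theorem \ref{t:count} could apply. By \cite[Proposition 3.1]{FBKLS}, Theorem \ref{t:count} also gives the bound $C\exp(-n^c)$ for every pair $(M,p)$ considered in that paper.
\end{remark}

\subsection{The limits of a density increment}
An iteration that gives up a constant proportion of the coordinates each time the density doubles cannot get beyond $n^{-c}$, whatever inverse theorem it uses. We shall fix only $\log^{O(1)}(2/\alpha)$ coordinates. This does not make $A$ pseudorandom: a Hamming ball, for instance, still correlates with functions of low degree after such a restriction. We leave this structure in place and remove its effect on the count.

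\subsection{Outline of the proof}\

\emph{Step 1: no abelian embeddings (Section \ref{s:embed}).} We follow the reduction in \cite{FBKLS} to the rank of a matrix. Estimating all conjugates of an algebraic number at once, through its Mahler measure, shows that $k+O(\log k)$ rows suffice.

\emph{Step 2: an inverse theorem (Section \ref{s:inverse}).} We need the inverse theorem of \cite{CSP7} with polynomial bounds, and include a proof. Its first step is taken from \cite{CSP7}, and its second starts from the swap form of \cite{CSP6}. Related Cauchy--Schwarz arguments appear in \cite{BM,Cos}. It follows that the count of noisy progressions is close to a polynomial of low degree in the noise rate.

\emph{Step 3: a revealing process (Section \ref{s:process}).} We sample a point of $A$ one coordinate at a time, in such a way that the strongly biased coordinates are hard to predict. Related processes occur in Marton's coupling \cite{Mar} and in work of Eldan, Wigderson and Wu \cite{EWW}. The preliminary restriction is a variant of the passage to a resilient function in \cite{HHM}.

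\emph{Step 4: reweighting (Section \ref{s:weight}).} Each small bias of one point is produced by a change of $\mu$ that preserves the marginals of the other points. This gives weights $F_j$ supported on $A$. Subtracting these changes gives pseudorandom functions $H_j$.

\emph{Step 5: removing the noise (Section \ref{s:proof}).} After a very small amount of noise, the $F_j$ and the $H_j$ have nearly the same count, which is close to $1$. We extrapolate to zero noise, in the spirit of the polynomial method of Nisan and Szegedy \cite{NS}.

\subsection{Existing results and the remaining gap}
For $k=2$ and odd $p$, the classical rank argument (see \cite{Alon}) gives more than Theorem \ref{t:main}. The matrix $\prod_i(1_{x_i'=x_i}-1_{x_i'=x_i+2})$ has rank $(p-1)^n$ and restricts to the identity on a set without progressions. The density bound is therefore new for $k\ge3$. The best earlier bounds that we know of are $(\log\log\log n)^{-c}$ for $k=3$, from \cite{CSP6}, and that of \cite{FBKLS} for $k\ge4$.

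Since single points have density $p^{-n}$, Theorem \ref{t:main} is optimal up to the value of $c$. The natural conjecture is a bound $e^{-cn}$. We do not prove it, and our exponent depends on $k$ and $p$. That conjecture would imply the Erd\H{o}s--Szemer\'edi sunflower conjecture for $k$ petals, by the reduction of \cite{ASU}, because each coordinate of a progression is constant or takes $k$ distinct values. The sunflower conjecture was proved for $k\ge4$ only recently \cite{BHL}.

\section{Notation and background}\label{s:notation}

The letters $C,c$ denote positive constants that may change from line to line. They never depend on $n$ or on the sets and functions under study. Functions are real valued, and \emph{$1$-bounded} means bounded by $1$ in absolute value. We write $\pi(B)$ for $\pi^{\otimes n}(B)$, and
\[
\Lambda_\mu(f_1,\dots,f_k)=\E_{(x_1,\dots,x_k)\sim\mu^{\otimes n}}\prod_jf_j(x_j).
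\]
The string $x^{i\to a}$ is $x$ with its $i$th entry replaced by $a$. A \emph{$t$-random set} contains each coordinate independently with probability $t$.

The noise operator $T_z$ multiplies the Efron--Stein component of degree $d$ by $z^d$. For $0\le z\le1$, it averages a function over the coordinates in a $(1-z)$-random set. It acts on signed measures through their densities. We use two standard facts about a finite probability space; see \cite{Mos} and \cite[Chapter 10]{OD}.

\begin{enumerate}
\item[(N1)] Let $\mathcal K$ be the conditional expectation operator of a pair of finitely valued random variables whose bipartite support graph is connected. There is $\rho\in(0,1)$ with $\|\mathcal K^{\otimes n}f\|_2\le\|T_\rho f\|_2$. If the two variables have the same law, then also $\la f,\mathcal K^{\otimes n}f\ra\le\la f,T_\rho f\ra$.
\item[(N2)] For each $\rho\in(0,1)$ there is $r\in(1,2)$ with $\la f,T_\rho g\ra\le\|f\|_r\|g\|_r$.
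\end{enumerate}

We write $\KL$ for relative entropy, and use the chain rule and Pinsker's inequality freely. Relative to a product measure, the relative entropies of the one-coordinate marginals sum to at most that of the joint law. By Shearer's inequality, the marginal on a $t$-random set has on average at most $t$ times the relative entropy of the joint law. Finally, the negative part of $\log(dP/dP')$ has $P$-mean at most $1$, so
\begin{equation}\label{e:lr}
P\big(dP/dP'>e^u\big)\le(\KL(P\|P')+1)/u\qquad(u>0).
\end{equation}

\section{No abelian embeddings with few steps}\label{s:embed}

Put $h=\lceil C_0\log k\rceil$, $M=k+h$ and $Y=\{0,2,\dots,M\}$.

\begin{proposition}\label{p:embed}
If $C_0$ is large enough, there is a set $\mathcal P_k$ of primes, bounded as in Theorem \ref{t:main}, such that every prime $p\notin\mathcal P_k$ exceeds $M^{k-1}$ and the law of $(x,x+y,\dots,x+y^{k-1})$, with $(x,y)$ uniform in $\F_p\times Y$, has no nontrivial abelian embedding.
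\end{proposition}

For $2\le y_1<\dots<y_r$, let $\Delta_{y_1,\dots,y_r}(z)=\det(z^{y_i^j}-1)_{1\le i,j\le r}$. We quote three results.
\begin{enumerate}
\item[(E1)] The polynomial $\Delta_{y_1,\dots,y_r}$ is monic of degree $\sum_iy_i^i$ \cite[Lemma 5.8]{FBKLS}.
\item[(E2)] Suppose $p>M\ge k$ and the law above has a nontrivial abelian embedding. Then for some prime $q\ne p$, an element of order $p$ in $\overline\F_q^\times$ is a root of every $\Delta_{y_1,\dots,y_{k-1}}$ with $y_{k-1}\le M$ \cite[Lemmas 3.4 and 3.7, Section 5.1]{FBKLS}.
\item[(E3)] Let $\lambda\ne0$ be an algebraic integer of degree $d$ that is not a root of unity. Its Mahler measure $\mathrm M(\lambda)=\prod_{\lambda'}\max(1,|\lambda'|)$, the product being over its conjugates, satisfies $\log\mathrm M(\lambda)\ge c(\log3d)^{-3}$, with $c$ absolute \cite{Dob}.
\end{enumerate}

\begin{lemma}\label{l:rank}
Let $\lambda\ne0$ be an algebraic number that is not a root of unity. For each $1\le r<k$ there are $2\le y_1<\dots<y_r\le r+h$ with $\Delta_{y_1,\dots,y_r}(\lambda)\ne0$.
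\end{lemma}

\begin{proof}
For $r=1$ take $y_1=2$. Suppose the statement first fails at $r\ge2$. Then $\Delta_{2,\dots,r+1}(\lambda)=0$, so $\lambda$ is an algebraic integer of degree $d\le2(r+1)^r$. Choose $y_1,\dots,y_{r-1}$ as in the statement for $r-1$, so that $y_i\le i+h$. Put $\Delta'=\Delta_{y_1,\dots,y_{r-1}}$ and $y=r+h$.

The determinant $\Delta_{y_1,\dots,y_{r-1},y}$ vanishes at each conjugate $\lambda'$ of $\lambda$. It is the sum of $z^{y^r}\Delta'(z)$ and at most $2^rr!$ terms $\pm z^e$. Exponents are largest when larger rows are matched with larger columns, so $e\le y^{r-1}+\sum_{i<r}(i+h)^{i+1}$ in each of these terms. Hence
\[
|\Delta'(\lambda')|\le2^rr!\,\max(1,|\lambda'|)^{-G},\qquad G=y^r-y^{r-1}-\sum_{i<r}(i+h)^{i+1},
\]
the case $|\lambda'|\le1$ being trivial. We have $y^r-y^{r-1}-(y-1)^r\ge(r-1)(y-1)^{r-1}$. The terms with $i\le r-2$, which are absent if $r=2$, sum to at most $\sum_{l<r}(y-2)^l\le(y-1)^{r-1}$. Thus $G\ge(y-1)^{r-1}$.

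The product of the numbers $\Delta'(\lambda')$ is a nonzero integer, so $G\log\mathrm M(\lambda)\le d\log(2^rr!)$. By (E3),
\[
\Big(1+\frac{h-2}{r+1}\Big)^{r-1}\le Cr^9
\]
with $C$ absolute. The left side is at least $2^{\min(h-2,r+1)/3}$ and at least $(h-2)/3$. If $r+1\ge h-2$, the first bound gives $h=O(\log k)$. Otherwise it gives $r=O(1)$, and then the second gives $h=O(1)$. Both conclusions fail for large $C_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:embed}]
The minors in (E2) have degree at most $D=kM^k=\exp(O(k\log k))$, and their coefficients have absolute sum at most $2^kk!$. Put all primes up to $D+1$ into $\mathcal P_k$. Suppose a larger prime $p$ admits an embedding, and let $\lambda\in\overline\F_q$ be as in (E2). Then $\lambda$ is a root of a monic irreducible factor $g\ne z$ of $\Delta_{2,\dots,k}\in\Z[z]$.

If $g$ were the $m$th cyclotomic polynomial, then $p\mid m$ and $p-1\le\deg g\le D$, which is excluded. So by Lemma \ref{l:rank} some minor $\Delta$, which we fix in terms of $g$, is coprime to $g$. Their resultant is a nonzero multiple of $q$. The Mahler measure of $g$ is at most that of $\Delta_{2,\dots,k}$, hence at most $2^kk!$, so the resultant has absolute value at most $(2^kk!)^{2D}$. There are at most $D$ choices of $g$, then $\exp(O(k\log k))$ choices of $q$, and then at most $D$ choices of $\lambda$. These determine $p$, and $p<q^D\le\exp\exp(O(k\log k))$. Add these primes to $\mathcal P_k$.
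\end{proof}

\section{An inverse theorem with polynomial bounds}\label{s:inverse}

\begin{theorem}\label{t:inverse}
Let $\mu$ be a distribution on $\Sigma_1\times\dots\times\Sigma_k$ with no nontrivial abelian embedding. There are $\rho,c\in(0,1)$ such that $|\Lambda_\mu(f_1,\dots,f_k)|\le\min_j\|T_\rho f_j\|_2^c$ for all $n$ and all $1$-bounded $f_j$.
\end{theorem}

\begin{proof}
We induct on $k$. The case $k=1$ is trivial, and by symmetry it suffices to treat $j=1$. Put $S=\supp\mu$ and $\epsilon=|\Lambda_\mu(f_1,\dots,f_k)|$. Call a quantity \emph{large} if it is at least $\epsilon^C$, with $C=C(\mu)$.

The induction hypothesis is used as follows. Let $\nu=\theta\nu_1+(1-\theta)\nu_2$ be a distribution with $k-1$ positions, where $\nu_1$, on the supports of its marginals, has no nontrivial embedding. Sample from $\nu^{\otimes n}$ by first choosing which coordinates come from $\nu_2$, and their values. If a correlation of $1$-bounded functions under $\nu$ is large, then induction and Jensen's inequality show that
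\begin{equation}\label{e:ind}
\E\la f',T_\rho f'\ra\text{ is large.}
\end{equation}
Here $f'$ is the resulting restriction of any one of the functions, and the noise refers to the marginal of $\nu_1$.

\emph{Swapping two copies.} Let $D(x_k)=\E[\prod_{j<k}f_j(x_j)\mid x_k]$, so that $\Lambda_\mu(f_1,\dots,f_{k-1},D)=\|D\|_2^2\ge\epsilon^2$. Draw two samples from $\mu$ that are conditionally independent given a common first entry, and let $\nu$ be the law of the $k-1$ remaining pairs of entries. By Cauchy--Schwarz, the functions $f_j\otimes f_j$, $1<j<k$, and $D\otimes D$ have large correlation under $\nu$.

Let $\nu_1$ be the corresponding law for two equal samples from $\mu$. It is a copy of a marginal of $\mu$, so has no nontrivial embedding. Take $\theta$ so small that $\nu_2$ has the same support as $\nu$. Writing the noise in \eqref{e:ind} as an average over a random set $I$, we find that
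\[
\E_I\,\E_{u,u'}\,\E_{w,w'}\,D(u,w)D(u',w)D(u,w')D(u',w')
\]
is large. Here $I$ is $t$-random for a constant $t\in(0,1)$, and $u,u'$ are independent strings on $I$. The pairs $(w_i,w_i')$, $i\notin I$, are independent, with both marginals $\mu_k$ and the same support as the last pair under $\nu$. This support contains the diagonal. It is connected, since otherwise the support of $(a_1,a_k)$ under $\mu$ would be disconnected, and a component would give an embedding.

Apply (N1) to $D(u,\cdot)D(u',\cdot)$. This replaces $(w,w')$ by a pair that is independent on a second random set $I'$ and equal elsewhere. Let $D'$ be the restriction of $D$ to $I\cup I'$ at those common values. Then
\begin{equation}\label{e:swap}
\E\la D'^{\otimes m},\Phi D'^{\otimes m}\ra\text{ is large}
\end{equation}
for $m=2$ and some full shuffle $\Phi$. By a \emph{shuffle} of $m$ strings we mean an operator that permutes their $m$ letters independently at each coordinate, according to a fixed law on the symmetric group. It is \emph{full} if this law has full support.

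\emph{Shuffling many copies.} We pass from $m$ to $2m-1$ in \eqref{e:swap}. Let $f$ be $1$-bounded and $F=f^{\otimes(2m-1)}$. Let $\Phi_1$ be $\Phi$ acting on the copies $1,\dots,m$, and let $\Phi_2$ be $\Phi$ acting on the copies $2m-1,\dots,m$, in this order. With $g(x)=\la(\Phi f^{\otimes m})(\cdot,x),f^{\otimes(m-1)}\ra$, we have
\[
\la\Phi_1F,\Phi_2F\ra=\|g\|_2^2\ge\la g,f\ra^2=\la f^{\otimes m},\Phi f^{\otimes m}\ra^2.
\]
The shuffle $\Psi=\Phi_1^*\Phi_2\Phi_2^*\Phi_1$ is positive semidefinite, and $\|F\|_2\le1$. Hence
\[
\la F,\Psi^lF\ra\ge\la F,\Psi F\ra^l\ge\la f^{\otimes m},\Phi f^{\otimes m}\ra^{4l}\qquad(l\ge1).
\]
The support of $\Psi$ contains the identity and generates the symmetric group, so some $\Psi^l$ is full. By Jensen's inequality, \eqref{e:swap} holds for arbitrarily large constants $m$.

\emph{Removing the last position.} Expand each of the $2m$ copies of $D$ in \eqref{e:swap} by its definition. This gives a large correlation of the functions $f_j^{\otimes2m}$, $j<k$, under a distribution $\nu$ with $k-1$ positions. A sample from $\nu$ comes from an array $(\ba^1,\dots,\ba^m;\bb^1,\dots,\bb^m)\in S^{2m}$, each member of which has law $\mu$. Position $j$ receives the word of $j$th entries. Every array whose two halves have the same multiset of $k$th entries has positive probability.

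The natural maps into $\bigoplus_j\Z^{\Sigma_j}$, modulo the vectors $\sum_je_{a_j}$ with $\ba\in S$, form an embedding and so are constant. Fix $a_0\in\Sigma_1$. It follows that for each $a\in\Sigma_1$ there is $\xi_a\in\Z^S$ with first marginal $e_a-e_{a_0}$ and all other marginals zero. Choose $m$, and a multiset $\mathcal M$ of $m$ elements of $S$, so that every multiplicity in $\mathcal M$ exceeds $\max_a\|\xi_a\|_1$. Let $R_a$ be the set of arrays with $\sum_le_{\ba^l}-\sum_le_{\bb^l}=\xi_a$, and let $\nu_1$ be the image of the uniform law on $\bigcup_aR_a$. Then $\supp\nu_1\subseteq\supp\nu$.

We claim that every embedding $(\sigma_j)_{j<k}$ of $\nu_1$ is trivial. Every array in $R_a$ has a matched pair $\ba^l=\bb^{l'}$. Letting its common value range over $S$ gives an embedding of $\mu$ with last map zero, so this move changes no $\sigma_j$. Such moves connect $R_a$. Indeed, to transpose $\ba^l$ with $\ba^{l''}$, change the matched pair to $\ba^{l''}$, and then change the pair at $(l'',l')$ to the original value. Thus each half can be reordered freely, and a maximal family of disjoint matched pairs can be given a fixed value. So each $\sigma_j$ is constant on each $R_a$.

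For $j\ge2$, the multisets $\mathcal M+\xi_a$ and $\mathcal M$ have the same $j$th entries. Suitable orderings of $(\mathcal M+\xi_a;\mathcal M)$ therefore give a word in position $j$ that does not depend on $a$. Hence $\sigma_j$ is constant for $j\ge2$, and so is $\sigma_1$. This proves the claim. In the same way, suitable orderings give words $(a,w_0)$ in position $1$, with $w_0$ independent of $a$.

Now \eqref{e:ind} says that $\E f_1^{\otimes2m}(w)f_1^{\otimes2m}(w')$ is large, where the pairs $(w_i,w_i')$ are independent and identically distributed, and take each value $((a,w_0),(a_0,w_0))$ with positive probability. The first letter has law $\mu_1$, and its support graph with the other $4m-1$ letters is connected. Conditioning on those letters and using (N1) shows that $\|T_\rho f_1\|_2$ is large for some $\rho<1$.
\end{proof}

Let $\mathsf C_d$ be the Chebyshev polynomial of degree $d$ for the interval $[0,1]$. Recall that a polynomial $P$ of degree at most $d$ with $|P|\le1$ on $[0,1]$ satisfies
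\begin{equation}\label{e:cheb}
|P(1+u)|\le\mathsf C_d(1+u)\le e^{2d\sqrt u}\qquad(u\ge0).
\end{equation}

\begin{corollary}\label{c:analytic}
For $\mu$ as in Theorem \ref{t:inverse} there is $\rho\in(0,1)$ such that $G(z)=\Lambda_\mu(T_zf_1,\dots,T_zf_k)$ has the following properties.
\begin{enumerate}
\item[(a)] For all $f_j$ and all $z\in[0,1]$, $|G(z)|\le C\prod_j\|T_\rho f_j\|_{4k}$.
\item[(b)] If the $f_j$ are $1$-bounded, then for every $d$ some polynomial of degree at most $d$ is within $Ce^{-cd}$ of $G$ on $[0,1]$.
\end{enumerate}
\end{corollary}

\begin{proof}
Expand $T_z=\sum_d\mathsf C_d(z)U_d$. The operator $U_d$ is the average of $\mathsf C_d(z)T_z$ under the arcsine law on $[0,1]$, doubled if $d\ge1$. So it has norm at most $2$ on $L^1$ and $L^\infty$, and $U_df$ has no component of degree less than $d$. For $1$-bounded $f_j$, Theorem \ref{t:inverse} and the trivial bound give
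\[
|\Lambda_\mu(U_{d_1}f_1,\dots,U_{d_k}f_k)|\le2^k\min_j\min\big(e^{-cd_j},\|f_j\|_1\big)\le2^k\prod_je^{-cd_j/(2k)}\|f_j\|_1^{1/(2k)}.
\]
Discarding the terms with $\sum_jd_j>d$ proves (b). By \eqref{e:cheb}, there is also a constant $z_*>1$ with $|G(z)|\le C\prod_j\|f_j\|_1^{1/(2k)}$ on $[0,z_*]$.

Splitting a function $f$ with $\|f\|_{4k}=1$ according to its size, write $f=\sum_{l\ge0}2^lf^{(l)}$, where $f^{(l)}$ is $1$-bounded and $\|f^{(l)}\|_1\le2^{-4k(l-1)}$. Summing gives $|G(z)|\le C\prod_j\|f_j\|_{4k}$ on $[0,z_*]$ for arbitrary $f_j$. Applied to $T_{1/z_*}f_j$, this is (a) with $\rho=1/z_*$.
\end{proof}

\section{A revealing process}\label{s:process}

Fix $s\in(0,\frac12]$ and an integer $R\ge1$. In this section constants may depend on $\pi$ and $s$, but not on $R$. Set
\[
\gamma_0=1-s,\quad\gamma_1=\dots=\gamma_R=\tfrac12,\quad\gamma_{R+1}=1,\qquad\theta_m=2^{-m/2},\qquad\zeta=\prod_{m=0}^R(1+\theta_m)\le e^4.
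\]

\subsection{Definition of the process}
A \emph{state} is a string $y\in(\Sigma\cup\{*\})^n$, and $i$ is \emph{hidden} if $y_i=*$. For $B\subseteq\Sigma^n$, let $B_y$ be the corresponding restriction of $B$ to the hidden coordinates, and let $g_B(y)=\pi(B_y)$.

The reference process $\Prob_0$ starts with all coordinates hidden. It performs steps $(m,i)$, for $0\le m\le R+1$ and $1\le i\le n$, in lexicographic order. We call $m$ the \emph{round}. At step $(m,i)$, if $i$ is hidden, it is revealed with probability $\gamma_m$ and receives a value drawn from $\pi$. The final state is a string $x\in\Sigma^n$.

Define functions $V_{m,i}=V^B_{m,i}$ of the state backwards, starting from $V_{R+1,n}=g_B$. Let $V_{m,i-1}(y)$ be the mean of $V_{m,i}$ after the reference step $(m,i)$ from $y$, and let
\[
V_{m,n}=V_{m+1,0}^{\,1+\theta_m}\qquad(0\le m\le R).
\]
Write $v(B)=V_{0,0}(*,\dots,*)$. Then $V_{0,0}(y)=v(B_y)$ and $V_{R+1,i}=g_B$. Jensen's inequality gives $v(B)\ge\pi(B)^\zeta$. Each of these functions satisfies
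\begin{equation}\label{e:sub}
V(y)\le\E_{a\sim\pi}V(y^{i\to a})\qquad\text{whenever }y_i=*,
\end{equation}
since this property holds for $g_B$ and is preserved by both operations.

For nonempty $B$, the \emph{$B$-process} $\Prob$ is obtained by multiplying the probability of each transition $y\to y'$ at step $(m,i)$ by $V_{m,i}(y')/V_{m,i-1}(y)$. It ends in $B$. Its last round draws $x$ from $\pi^{\otimes n}$ conditioned on $B$ and on the current state. Since $V\le1$, telescoping gives
\begin{equation}\label{e:dens}
d\Prob/d\Prob_0\le1_B(x)/v(B).
\end{equation}
By \eqref{e:sub}, a hidden coordinate $i$ is revealed at step $(m,i)$ with probability at least $\gamma_m$. Its value then has law $\phi\pi$, where the density $\phi(a)$ is proportional to $V_{m,i}(y^{i\to a})$. The \emph{bias} of the step is $b_{m,i}=\|\phi-1\|_\infty$, or $0$ if $i$ was not hidden. It is determined before the step is taken. The chain rule and Pinsker's inequality give
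\begin{equation}\label{e:energy}
\E\sum_{m,i}b_{m,i}^2\le C\log(1/v(B)).
\end{equation}

\subsection{Biases on a fixed set}
The powers $1+\theta_m$ reward the early revelation of biased coordinates. The next lemma makes this precise.

\begin{lemma}\label{l:tail}
There are $c_0=c_0(\pi)>0$ and $r_0=r_0(\pi,s)\in(\frac12,1)$ such that, for all nonempty $B$ and all $J\subseteq[n]$,
\[
\E\exp\Big(c_0\sum_{i\in J}\Big(sb_{0,i}^2+\sum_{m=1}^R\theta_mb_{m,i}^2\Big)\Big)\le\Big(\frac{\|v(B_u)\|_{L^{r_0}(u\sim\pi^J)}}{v(B)}\Big)^{1/2}.
\]
In particular, taking $J=[n]$, we have $v(B)\le\pi(B)^{1/r_0}$.
\end{lemma}

\begin{proof}
For densities on $(\Sigma,\pi)$, let $h(\phi,\psi)=1-\E\sqrt{\phi\psi}$ be the squared Hellinger distance. Then $h(\phi,1)\le2h(\phi,\psi)+2h(\psi,1)$. Also $h(\psi,1)$, $\|\psi-1\|_\infty^2$ and $\E\psi\log\psi$ are comparable, with constants depending on $\pi$. H\"older's inequality gives $\|\psi\|_{1/(1+\theta)}\le\|\psi\|_{1/2}^\theta$ for $0\le\theta\le1$, and Jensen's gives $\E\psi^r\ge\exp(-(1-r)\E\psi\log\psi)$. So for $r_0$ close enough to $1$,
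\begin{equation}\label{e:norms}
\|\psi\|_{1/(1+\theta)}\le1-\theta h(\psi,1),\qquad\|\psi\|_{r_0}\ge1-\tfrac s2h(\psi,1).
\end{equation}

Put $a_0=r_0$ and $a_m=1$ for $m\ge1$. Let $y$ be the state at time $(m,i)$, that is, after $i$ steps of round $m$. Let $u'$ and $u''$ range over assignments to the hidden coordinates of $J$ that are at most $i$ and greater than $i$, respectively. Define
\[
N=\Big\|\,\|V_{m,i}(y^{u',u''})\|_{L^{a_m}(u'')}\Big\|_{L^{1/(1+\theta_m)}(u')},\qquad X=N/V_{m,i}(y).
\]
Initially $\sqrt X$ is the right side of the lemma. Passing from time $(m,n)$ to $(m+1,0)$ replaces $X$ by $X^{1/(1+\theta_m)}$, which is at least $1$ by \eqref{e:sub}. So $X$ does not increase between rounds, and $X\ge1$ after round $R$.

Both exponents in $N$ are at most $1$, so $N$ is a concave function of the array of values of $V_{m,i}$. Hence a step with $i\notin J$ does not increase the mean of $X$, nor that of $\sqrt X$. A step at a revealed coordinate changes nothing.

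Suppose now that $i\in J$ is hidden, and let $X^-,X^+$ be the values before and after the step. Let $N_a$ be the value of $N$ if $i$ is revealed as $a$, and put $\psi(a)=N_a/\bar N$, where $\bar N=\E_aN_a$. If $i$ stays hidden, then $N$ becomes $\bar N\|\psi\|_{1/(1+\theta_m)}$. Before the step, $N\ge\bar N\|\psi\|_{a_m}$ by Minkowski's inequality, because $a_m\ge1/(1+\theta_m)$. Put $\bar V=\E_aV_{m,i}(y^{i\to a})$ and $V_*=V_{m,i}(y)$. Then
\[
\E\sqrt{X^+}=\sqrt{\bar N}\ \frac{\gamma_m\sqrt{\bar V}\,\E\sqrt{\phi\psi}+(1-\gamma_m)\sqrt{V_*\|\psi\|_{1/(1+\theta_m)}}}{\gamma_m\bar V+(1-\gamma_m)V_*}.
\]
By Cauchy--Schwarz and \eqref{e:norms},
\[
\frac{(\E\sqrt{X^+})^2}{X^-}\le\frac{1-\gamma_mh(\phi,\psi)-(1-\gamma_m)\theta_mh(\psi,1)}{\|\psi\|_{a_m}}.
\]
This is at most $1-\frac s4h(\phi,1)$ if $m=0$, and at most $1-\frac14\theta_mh(\phi,1)$ if $1\le m\le R$. Thus, for small $c_0$, the product of $\sqrt X$ with the exponential accumulated so far is a supermartingale. The lemma follows.
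\end{proof}

Put $r=(1+r_0)/2$. Call a nonempty set $B$ \emph{$\eta$-regular} if
\begin{align}
v(B')&\le v(B)\,(\pi(B')/\pi(B))^{1/r}&&\text{for all }B'\subseteq B,\label{e:R1}\\
\|v(B_u)\|_{L^{r_0}(u\sim\pi^J)}&\le e^{\eta|J|}v(B)&&\text{for all sets }J\text{ of coordinates.}\label{e:R2}
\end{align}

\begin{lemma}\label{l:regular}
Let $\pi(A)=\alpha>0$ and $\eta>0$. Some restriction of $A$ that fixes at most $\zeta\eta^{-1}\log(1/\alpha)$ coordinates contains an $\eta$-regular set $B$ with $v(B)\ge\alpha^C$. The constant $C$ does not depend on $\eta$.
\end{lemma}

\begin{proof}
Let $|y|$ be the number of revealed coordinates of $y$. Choose $y$ and a nonempty $B\subseteq A_y$ that maximize $v(B)\pi(B)^{-1/r}e^{-\eta|y|}$. Maximality gives \eqref{e:R1}. It also gives $v(B_u)^r\le e^{r\eta|J|}v(B)^r\pi(B_u)/\pi(B)$, and averaging over $u$ gives \eqref{e:R2}. By comparison with $A$ and by Lemma \ref{l:tail},
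\[
\alpha^\zeta\le v(B)\pi(B)^{-1/r}e^{-\eta|y|}\le\pi(B)^{1/r_0-1/r}e^{-\eta|y|}.
\]
This bounds $|y|$, and shows that $\pi(B)$ and then $v(B)$ are at least $\alpha^C$.
\end{proof}

\subsection{Biases in the first round}

\begin{lemma}\label{l:first}
For every $C_1$ there is $C_2$ with the following property. Let $L\ge2$ and $\tau,2^{-R}\in[L^{-C_1},1]$. If $B$ is $\eta$-regular with $\eta\le L^{-C_2}$ and $v(B)\ge e^{-L}$, then $\Prob(\max_ib_{0,i}>\tau)\le1/L$.
\end{lemma}

\begin{proof}
We first show that a biased coordinate can be guessed from the final point $x$, and then that regularity forbids this. Write $g=g_B$, let $y^R$ be the state after round $R$, and let $\mathcal F_i$ be the history up to time $(0,i)$.

For any set $B'$, the ratio $V^{B'}/V^B$ is a supermartingale within each round. If in round $m$ we raise it to the power $\prod_{l=m}^R(1+\theta_l)^{-1}$, we get a supermartingale throughout. Hence, with $y$ the state at time $(0,i)$,
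\begin{equation}\label{e:ratio}
\E\big[g_{B'}(y^R)/g(y^R)\,\big|\,\mathcal F_i\big]^\zeta\le V^{B'}_{0,i}(y)/V^B_{0,i}(y).
\end{equation}

\emph{A bias persists.} Consider the first $i$ with $b_{0,i}>\tau$, if there is one. Let $a$ and $a'$ maximize and minimize $\phi$ at this step, so that $\phi(a')/\phi(a)\le(1+\tau)^{-1}$. Let $\cE$ be the event that this $i$ exists and is revealed as $a$ at this step. Then $\Prob(\cE)\ge c\,\Prob(\max_ib_{0,i}>\tau)$. Put $I=i$ on $\cE$ and $I=0$ otherwise. Applying \eqref{e:ratio} to $B'=\{x:x^{i\to a'}\in B\}$ gives, for an absolute $c_1>0$,
\[
\E\big[g((y^R)^{I\to a'})/g(y^R)\,\big|\,\cE\big]\le(1+\tau)^{-1/\zeta}\le1-2c_1\tau.
\]
Give the coordinates independent uniform labels in $[0,1]$, and let $Z_t$ consist of the hidden coordinates of $y^R$ with label at most $t$. For $x\in B$ and a set $Z$, let $x_{[Z]}$ be $x$ with $Z$ hidden, and define
\[
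\sigma_i(x,Z)=1-\min_{a''}g(x_{[Z]}^{i\to a''})/g(x_{[Z]}^{i\to x_i})\in[0,1],\qquad\sigma_0=0.
\]
As $t$ decreases from $1$, the ratio $g(x_{[Z_t]}^{I\to a'})/g(x_{[Z_t]})$ is a nonnegative supermartingale on $\cE$. Let $\cE^*$ be the event that $\cE$ holds and $\sigma_I(x,Z_t)\ge c_1\tau$ for all $t$. The maximal inequality gives $\Prob(\cE^*)\ge c_1\tau\Prob(\cE)$.

\emph{The coordinate can be guessed.} Let $Z$ be an independent $t'$-random set, where $t'=ts2^{-R}$, and put $\bar\sigma_i(x)=\E_Z\sigma_i(x,Z)$. Conditioning $\pi^Z$ on $B_{x_{[Z]}}$ gives a law of relative entropy $\log(1/g(x_{[Z]}))$. By Pinsker's inequality for its marginals,
\[
\sum_{i\in Z}\sigma_i(x,Z)^2\le C\log(1/g(x_{[Z]})).
\]
The value $\sigma_i(x,Z)$ does not depend on whether $i\in Z$, and $\E[1/g(x_{[Z]})]\le e^L$ by \eqref{e:dens}. Therefore $\E\sum_i\bar\sigma_i(x)^2\le CL2^R/t$.

Put $w_i(x)=\Prob(I=i\mid x)$. For $w\in\{1,\frac12,\frac14,\dots\}$, let $I_w=I$ if $w/2<w_I(x)\le w$, and $I_w=0$ otherwise. Given $x$, this variable takes at most $3/w$ values. Under $\Prob_0$, the set $Z_1$ is $s2^{-R}$-random and independent of $x$. So by \eqref{e:dens}, the law of $Z_1$ given $(x,I_w)$ has mean relative entropy at most $L+\log(3/w)$ from that of such a set. By Shearer's inequality, the law of $Z_t$ given $(x,I_w)$ has mean relative entropy at most $t(L+\log(3/w))$ from that of $Z$. Take $t=\sqrt w$. Pinsker's inequality and Cauchy--Schwarz give
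\[
\E\sigma_{I_w}(x,Z_t)\le\sqrt{t(L+\log(3/w))}+\Big(w\,\E\sum_i\bar\sigma_i(x)^2\Big)^{1/2}\le Cw^{1/5}\sqrt{L2^R}.
\]
Summing over $w<2\kappa$, we obtain for every $\kappa>0$
\begin{equation}\label{e:guess}
\Prob(\cE^*,\ w_I(x)\le\kappa)\le C\tau^{-1}\kappa^{1/5}\sqrt{L2^R}.
\end{equation}

\emph{Using regularity.} For $i\in[n]$ let $B_i=\{x\in B:w_i(x)>\kappa\}$ and $p_i=\pi(B_i)/\pi(B)$. Then $\sum_ip_i\le1/\kappa$, so $J=\{i:p_i>\kappa'\}$ has at most $1/(\kappa\kappa')$ elements. Lemma \ref{l:tail} and \eqref{e:R2} give $\E\sum_{i\in J}b_{0,i}^2\le C\eta|J|$, and hence
\begin{equation}\label{e:inJ}
\Prob(I\in J)\le C\eta/(\kappa\kappa'\tau^2).
\end{equation}
Let $q_i=\Prob(x\in B_i\mid\mathcal F_i)$. By \eqref{e:ratio} and \eqref{e:R1}, $\E q_i^\zeta\le v(B_i)/v(B)\le p_i^{1/r}$. The event $I=i$ is determined by $\mathcal F_i$, so
\begin{equation}\label{e:outJ}
\Prob(\cE,\ I\notin J,\ x\in B_I)=\E\sum_{i\notin J}1_{I=i}\,q_i\le\Big(\sum_{i\notin J}p_i^{1/r}\Big)^{1/\zeta}\le\big(\kappa'^{\,1/r-1}/\kappa\big)^{1/\zeta}.
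\end{equation}
Choose $\kappa$, then $\kappa'$, and then $\eta$ to be small enough powers of $1/L$. The bounds \eqref{e:guess}, \eqref{e:inJ} and \eqref{e:outJ} make $\Prob(\cE^*)$ smaller than any prescribed power of $1/L$, which suffices.
\end{proof}

\section{Reweighting the progressions}\label{s:weight}

Let $\mu$ be as in Theorem \ref{t:count}, let $S=\supp\mu$, and let $\Gamma$ be the disjoint union of $\Sigma$ and $S$. Define a distribution $\hat\mu$ on $\Gamma^k$ as follows. Draw $\ba\sim\mu$ and an independent uniform $j\in\{0,\dots,k\}$. If $j\ne0$, replace the $j$th entry of $\ba$ by the whole tuple $\ba$. The marginals of $\hat\mu$ all equal one measure $\hat\pi$ of full support. Let $\pr_j\colon\Gamma\to\Sigma$ be the identity on $\Sigma$ and the $j$th entry on $S$. Then $(\pr_1,\dots,\pr_k)$ maps $\hat\mu$ to $\mu$.

The distribution $\hat\mu$ has no nontrivial abelian embedding. Indeed, its support contains $S$, so each $\sigma_j$ is constant on $\Sigma$, and the modified tuples force $\sigma_j(\ba)=\sigma_j(a_j)$.

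Call a signed measure on $S\subseteq\Gamma$ \emph{$j$-balanced} if its $l$th marginal vanishes for every $l\ne j$. Each signed measure $\nu$ of total mass zero on $\Sigma$ is the $j$th marginal of a $j$-balanced measure $\mathcal R_j\nu$, which we choose linearly in $\nu$. To see this, take a linear functional that vanishes on the tuple of marginals of every signed measure on $S$. It is an embedding into $\mathbb R$, so it consists of constants and vanishes on $(0,\dots,\nu,\dots,0)$.

\begin{proposition}\label{p:flat}
Let $\rho\in(0,1)$, let $q\ge2$ be even, and let $C_1\ge1$. There is $C$ such that the following holds whenever $\pi(A)=\alpha>0$, $L\ge C\log(2/\alpha)$ and $\tau=L^{-C_1}$. There is a restriction $A'\subseteq\Sigma^{n'}$ of $A$ with $n'\ge n-L^C$, and for each $j$ there are
\begin{itemize}
\item a random string $\hat x\in\Gamma^{n'}$ with $\pr_j\hat x\in A'$,
\item random $j$-balanced measures $\beta_1,\dots,\beta_{n'}$ with $|\beta_i|\le\tau\hat\pi$, and
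\item an event $\cG$,
\end{itemize}
for which the densities $F_j$ of $\E[1_\cG\delta_{\hat x}]$ and $H_j$ of $\E[1_\cG\bigotimes_i(\delta_{\hat x_i}-\beta_i)]$, relative to $\hat\pi^{\otimes n'}$, satisfy
\begin{enumerate}
\item[(a)] $0\le F_j\le e^{L^2}$, and $0\le T_zH_j\le e^{L^2}$ for $0\le z\le1-\tau$;
\item[(b)] $\|T_\rho H_j-1\|_q^q\le C/L$.
\end{enumerate}
\end{proposition}

The rest of this section proves the proposition.

\subsection{The construction}
Put $\rho_1=\sqrt\rho$. We may assume $\rho_1\le1-\tau$. Let $r_1<2$ be given by (N2) for $T_{\rho_1}$ on $(\Gamma,\hat\pi)$, and fix $r_2\in(r_1,2)$. Set
\[
K_0=\Big(1+\frac1{(1-\rho_1)\min\hat\pi}\Big)^q,\qquad K=K_0^{q^2},\qquad K_1=K^{r_2/(r_2-r_1)}.
\]
Choose $s$ so small that $\epsilon=5sK_1^2$ satisfies $4\epsilon\le\min(c_0,\min\pi)$. This is possible because $c_0$ does not depend on $s$. Next set
\[
N=L^2/\tau,\qquad\kappa=(NL)^{-1/(2/r_2-1)},\qquad N'=2N/\kappa,
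\]
and let $R$ be least with $\theta_RN'\le1/L$. Finally let $\eta=L^{-C_2}$, with $C_2$ so large that $\eta N'\le1/L$ and Lemma \ref{l:first} applies at the threshold $\tau/L$. Lemma \ref{l:regular} gives $A'$ and an $\eta$-regular $B\subseteq A'$ with $v(B)\ge e^{-L}$. We write $n$ for $n'$, and fix $j$.

A \emph{run} is the following refinement of the $B$-process. Take independent uniform variables $U_{m,i},\xi_i\in[0,1]$. At step $(m,i)$, reveal a hidden coordinate if $U_{m,i}$ is at most the probability that the $B$-process reveals it. In that case let $\phi$ be the density of its value, and put $\beta=\mathcal R_j((\phi-1)\pi)$.
\begin{itemize}
\item If $|\beta|\le\tau\hat\pi$, the step is \emph{light}. Put $\beta_i=\beta$, draw $\hat x_i\sim\hat\pi+\beta_i$, and put $\omega_i=\hat x_i$.
\item Otherwise the step is \emph{heavy}, and $b_{m,i}\ge c\tau>\tau/L$. Put $\beta_i=0$ and $\hat\phi=\phi\circ\pr_j$, and draw $\omega_i\sim\hat\pi$. If $\xi_i\ge1-\hat\phi(\omega_i)$, put $\hat x_i=\omega_i$. If not, say that $i$ is \emph{overwritten}, and draw $\hat x_i$ with law proportional to $(\hat\phi-1)_+\hat\pi$. Thus $\hat x_i\sim\hat\phi\hat\pi$.
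\end{itemize}
In both cases $x_i=\pr_j\hat x_i$ has law $\phi\pi$, as required. In both cases we also draw
\[
w_i^*\sim Q_i:=T_{\rho_1}(\delta_{\omega_i}-\beta_i),
\]
which is a probability measure. Given the past and all the variables $U,\xi$, the letter $w_i^*$ has law $\hat\pi$. Therefore
\begin{equation}\label{e:uniform}
w^*\sim\hat\pi^{\otimes n},\qquad w^*\text{ is independent of }(U,\xi).
\end{equation}

Let $P$ be the joint law of $\hat x$ and the rounds in which the coordinates are revealed. Let $P_0$ be the law in which the rounds follow the reference process and $\hat x\sim\hat\pi^{\otimes n}$ independently. Let $P_1$ be obtained from $P$ by drawing $\hat x_i\sim\hat\pi$ at heavy steps. If the history becomes impossible for $P$, we continue $P_1$ as in $P_0$, with $\beta_i=0$. By the chain rule, \eqref{e:dens} and \eqref{e:energy}, both $\KL(P\|P_0)$ and $\KL(P\|P_1)$ are $O(L)$. A step overwrites with probability at most its bias, so the expected number of overwritten coordinates is $O(L/\tau)$.

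Let $\cG$ be the event that round $0$ has no heavy step, that at most $N$ coordinates are overwritten, and that $dP/dP_0$ and $dP/dP_1$ are at most $e^{L^2}$. By Lemma \ref{l:first}, Markov's inequality and \eqref{e:lr},
\begin{equation}\label{e:good}
\Prob(\cG)\ge1-C/L.
\end{equation}
The bound on $F_j$ in (a) is immediate. For $0\le z\le1-\tau$, the measure $\bigotimes_iT_z(\delta_{\hat x_i}-\beta_i)$ is nonnegative. Its $P_1$-mean is $\hat\pi^{\otimes n}$, since each factor has conditional mean $\hat\pi$ when it is drawn. This proves the rest of (a).

\subsection{Overlaps}
Let $W$ be the set of overwritten coordinates if $\cG$ holds, and the empty set otherwise. Choose a $(1-\rho_1)$-random set $Z$ and a string $w\sim\hat\pi^{\otimes n}$. Independent runs, each conditioned on $w^*=w$ outside $Z$, will be called \emph{replicas}. By \eqref{e:uniform}, each replica has the law of a run. We mark a second replica with primes.

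\begin{lemma}\label{l:overlap}
Two replicas satisfy $\E K^{|W\cap W'|}\le1+C/L$.
\end{lemma}

\begin{proof}
\emph{Overlaps in a fixed set.} We first show that
\begin{equation}\label{e:fixed}
\E K_1^{|W\cap W'\cap J|}\le1+C/L\qquad\text{whenever }|J|\le N'.
\end{equation}
Let $m_i$ be the first $m$ with $U_{m,i}\le\gamma_m$, and put $u_i=\xi_i\theta_{m_i}$. Coordinate $i$ is revealed in round $m_i$ at the latest. So if $i\in W$ is overwritten in round $m$, then $m_i\ge m\ge1$ and $u_i\le\theta_mb_{m,i}$. Thus $|W\cap W'\cap J|\le O+O'$, where
\[
O=|\{i\in W\cap J:m_i'\ge1,\ u_i'\le u_i\}|
\]
and $O'$ is defined symmetrically. By \eqref{e:uniform}, the pairs $(m_i',u_i')$ are independent of each other and of the first replica. Moreover,
\[
\Prob(m_i'\ge1,\ u_i'\le u)\le\sum_{m\ge1}s2^{1-m}u/\theta_m\le5su.
\]
By Cauchy--Schwarz, the left side of \eqref{e:fixed} is at most
\[
\E K_1^{2O}\le\E\exp\Big(\epsilon\sum_{i\in W\cap J}u_i\Big)\le e^{C/L}\,\E e^{\epsilon S_1}.
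\]
Here $S_1$ is the sum of $\theta_mb_{m,i}$ over the overwriting steps with $i\in J$ and $1\le m\le R$, and we bounded the last round by $C\theta_RN'$. Let $S_2=\sum_{i\in J}\sum_{m=1}^R\theta_mb_{m,i}^2$. A step overwrites with conditional probability at most $b_{m,i}$, and $2\epsilon b_{m,i}\le1$. Hence $\E e^{2\epsilon S_1-4\epsilon S_2}\le1$. By Cauchy--Schwarz, Lemma \ref{l:tail} and \eqref{e:R2}, $\E e^{\epsilon S_1}\le(\E e^{4\epsilon S_2})^{1/2}\le e^{\eta N'}$. This proves \eqref{e:fixed}.

\emph{Reduction to a fixed set.} Let $f,f'\ge0$ be functions of $W,W'$, and let $\bar f,\bar f'$ be their conditional means given $w^*$ in a single run. By (N2),
\begin{equation}\label{e:hyper}
\E ff'=\la\bar f,T_{\rho_1}\bar f'\ra\le\|f\|_{r_1}\|f'\|_{r_1}.
\end{equation}
Choose $f,f'\ge0$ of unit $L^{r_2}$ norm that maximize $\mathcal M=\E ff'K^{|W\cap W'|}$. It suffices to bound $\mathcal M$. Let $\mathbb Q$ be the law with density $ff'K^{|W\cap W'|}/\mathcal M$. By the equality case of H\"older's inequality, its marginals have densities $f^{r_2}$ and $f'^{\,r_2}$. Put $p_i=\mathbb Q(i\in W)$ and $p_i'=\mathbb Q(i\in W')$. Testing maximality on $f1_{i\in W}$ and $f'1_{i\in W'}$ gives
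\[
\mathbb Q(i\in W\cap W')\le(p_ip_i')^{1/r_2}\le\tfrac12\big(p_i^{2/r_2}+p_i'^{\,2/r_2}\big).
\]
Both $\sum_ip_i$ and $\sum_ip_i'$ are at most $N$. So $J=\{i:\max(p_i,p_i')>\kappa\}$ has at most $N'$ elements, and $\mathbb Q(W\cap W'\not\subseteq J)\le N\kappa^{2/r_2-1}=1/L$. By H\"older's inequality,
\[
(1-1/L)\mathcal M\le\E ff'K^{|W\cap W'\cap J|}\le\|ff'\|_{r_2/r_1}\,\E K_1^{|W\cap W'\cap J|}.
\]
The first factor is at most $1$, by \eqref{e:hyper} for the $(r_2/r_1)$th powers of $f$ and $f'$. The second is bounded by \eqref{e:fixed}.
\end{proof}

\subsection{Proof of Proposition \ref{p:flat}(b)}
Let $d_i$ be the density of $\frac\rho{1-\rho_1}(\delta_{\hat x_i}-\delta_{\omega_i})$ relative to $\hat\pi$. It has mean zero, and vanishes unless $i$ is overwritten. We have
\[
T_\rho(\delta_{\hat x_i}-\beta_i)=\rho_1Q_i+(1-\rho_1)(1+d_i)\hat\pi.
\]
Expanding the tensor product and using \eqref{e:uniform}, we get $T_\rho H_j(w)=\E_ZX(Z,w)$, where
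\[
X(Z,w)=\E\Big[1_\cG\prod_{i\in Z}(1+d_i(w_i))\ \Big|\ w^*=w\text{ outside }Z\Big].
\]
For $1\le m\le q$, take $m$ replicas, indexed by $l$. Then
\[
\E X^m=\E\Big[\prod_l1_{\cG^l}\prod_{i\in Z}\E_{\hat\pi}\prod_l(1+d_i^l)\Big].
\]
Suppose that all the events $\cG^l$ hold. The factor at $i$ equals $1$ unless $i$ lies in at least two of the sets $W^l$, and its absolute value is always at most $K_0$. With $O=\sum_{l<l'}|W^l\cap W^{l'}|$, it follows that
\[
|\E X^m-1|\le q(1-\Prob(\cG))+3\,\E[K_0^O-1].
\]
H\"older's inequality gives $\E K_0^O\le\E K^{|W\cap W'|}$. So the right side is $O(1/L)$, by \eqref{e:good} and Lemma \ref{l:overlap}. Since $q$ is even, the binomial theorem gives $\|T_\rho H_j-1\|_q^q\le\E(X-1)^q=O(1/L)$. \qed

\section{Proofs of Theorems \ref{t:count} and \ref{t:main}}\label{s:proof}

In the presence of noise, balanced changes hardly affect the count.

\begin{lemma}\label{l:invisible}
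Fix $j$, $\delta\in(0,1)$ and $L\ge1$. For $l\ne j$ let $G_l=T_{1-\delta}\tilde G_l$, where $0\le\tilde G_l\le e^{L^2}$ on $\Gamma^n$. For a product probability measure $Q$ on $\Gamma^n$, let $D(Q)$ be the value of $\Lambda_{\hat\mu}$ on the $G_l$, with the density of $Q$ in position $j$. Let $Q'$ be another such measure, and suppose each $\beta_i=Q_i'-Q_i$ is $j$-balanced with $|\beta_i|\le\tau\hat\pi$. Then
\[
\big|\log(1+D(Q'))-\log(1+D(Q))\big|\le C\tau\delta^{-k-2}L^2.
\]
\end{lemma}

\begin{proof}
We may assume that no $G_l$ vanishes identically, so that all are positive. For $w\in\Gamma^n$ write $G_l(w^{i\to a})=G_l(w)(1+e_{l,i}(a))$. Let $T(\cdot,\cdot)$ be the transition kernel of $T_{1-\delta}$ on $\Gamma$. Reweighting the product law $\bigotimes_iT(w_i,\cdot)$ by $\tilde G_l$ gives a law of relative entropy at most $\log(e^{L^2}/G_l(w))$ from it. The function $T(a,\cdot)/T(w_i,\cdot)$ of the $i$th coordinate is bounded by $C/\delta$. Its mean is $1$ before the reweighting and $1+e_{l,i}(a)$ after it. By Pinsker's inequality,
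\begin{equation}\label{e:smooth}
\|e_{l,i}\|_\infty\le C/\delta,\qquad\sum_i\|e_{l,i}\|_\infty^2\le C\delta^{-2}\log(e^{L^2}/G_l(w)).
\end{equation}

For $0\le t\le1$, draw the $j$th string from $\bigotimes_i(Q_i+t\beta_i)$, and the other strings $w^l$ from $\hat\mu^{\otimes n}$ given the $j$th. Put $\Pi=\prod_{l\ne j}G_l(w^l)$ and $D_t=\E\Pi$. If the $j$th string has the letter $\ba\in S$ at $i$, then $w^l$ has the letter $a_l$ there. Hence
\[
\frac{dD_t}{dt}=\E\Big[\Pi\sum_i\sum_{\ba\in S}\beta_i(\ba)\prod_{l\ne j}(1+e_{l,i}(a_l))\Big],
\]
with $e_{l,i}$ taken at $w^l$. Expand the last product. The terms with at most one factor $e_{l,i}$ vanish, because $\beta_i$ is balanced. By \eqref{e:smooth} and the inequality $\Pi\log(1/\Pi)\le1$,
\[
\Big|\frac{dD_t}{dt}\Big|\le C\tau\delta^{-k-2}\,\E\big[\Pi\log(e^{kL^2}/\Pi)\big]\le C\tau\delta^{-k-2}L^2(1+D_t).
\]
Integrating in $t$ proves the lemma.
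\end{proof}

\begin{proof}[Proof of Theorem \ref{t:count}]
Let $\rho$ be given by Corollary \ref{c:analytic} for $\hat\mu$. Apply Proposition \ref{p:flat} with $q=4k$ and $C_1=5k+13$, taking $L$ to be a large constant multiple of $\log(2/\alpha)$. Put $\delta=L^{-5}$ and
\[
G(z)=\Lambda_{\hat\mu}(T_zF_1,\dots,T_zF_k).
\]

\emph{The count with noise.} Let $0\le z\le1-2\delta$. Writing $H_j=1+(H_j-1)$, we get from Corollary \ref{c:analytic}(a) and Proposition \ref{p:flat}(b) that
\[
\Lambda_{\hat\mu}(T_zH_1,\dots,T_zH_k)=1+O(L^{-1/q}).
\]
Replace $H_j$ by $F_j$ for one $j$ at a time. We have $z=(1-\delta)z'$ with $z'\le1-\delta\le1-\tau$. So by Proposition \ref{p:flat}(a), the functions in the other positions always satisfy the hypothesis of Lemma \ref{l:invisible}. Apply that lemma to
\[
Q=\bigotimes_iT_z(\delta_{\hat x_i}-\beta_i),\qquad Q'=\bigotimes_iT_z\delta_{\hat x_i}.
\]
Since $\tau\delta^{-k-2}L^2=1/L$, it gives $|D(Q')-D(Q)|\le C(1+D(Q))/L$. Multiplying by $1_\cG$ and averaging, we see that each replacement changes the count by $O(1/L)$. For large $L$, therefore, $|G-1|\le\frac1{10}$ on $[0,1-2\delta]$.

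\emph{Removing the noise.} As $F_j\le e^{L^2}$, Corollary \ref{c:analytic}(b) gives a polynomial $P$ of degree $d=O(L^2)$ with $|G-P|\le\frac1{10}$ on $[0,1]$. Then $|P-1|\le\frac15$ on $[0,1-2\delta]$. Since $d\sqrt\delta=O(L^{-1/2})$, a rescaling of \eqref{e:cheb} gives $|P(1)-1|\le\frac25$. Hence $G(1)\ge\frac12$.

\emph{Conclusion.} We have $F_j\le e^{L^2}1_{A'}\circ\pr_j$, so $\Lambda_\mu(1_{A'},\dots,1_{A'})\ge\frac12e^{-kL^2}$. Each of the at most $L^C$ fixed coordinates carries its prescribed constant tuple with probability at least $\min_a\mu(a,\dots,a)$. It follows that $\Lambda_\mu(1_A,\dots,1_A)\ge\exp(-CL^C)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\mathcal P_k$ be as in Proposition \ref{p:embed}, let $p\notin\mathcal P_k$, and let $\mu$ be the law described there. Its marginals are uniform and its support contains the constant tuples, so Theorem \ref{t:count} applies. Suppose $A$ has density $\alpha>0$ and contains no restricted progression. Then only the step $y=\vec0$ contributes to the count, and so
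\[
\exp\big(-C\log^C(2/\alpha)\big)\le|Y|^{-n}\le2^{-n}.
\]
Thus $\log(2/\alpha)\ge cn^{1/C}$, which gives the stated bound after adjusting the constants. Finally, since $p>M_k^{k-1}$, the residues $0,y_i,y_i^2,\dots,y_i^{k-1}$ are distinct whenever $y_i\in Y\setminus\{0\}$. So the points of every restricted progression are distinct.
\end{proof}

\begin{thebibliography}{BKLM24b}

\bibitem[Alo98]{Alon} N. Alon, \emph{On the capacity of digraphs}, European J. Combin. 19 (1998), 1--5.

\bibitem[ASU13]{ASU} N. Alon, A. Shpilka and C. Umans, \emph{On sunflowers and matrix multiplication}, Comput. Complexity 22 (2013), 219--243.

\bibitem[BC17]{BC} J. Bourgain and M.-C. Chang, \emph{Nonlinear Roth type theorems in finite fields}, Israel J. Math. 221 (2017), 853--867.

\bibitem[BHL26]{BHL} M. Buci\'c, F. He and H. Lee, \emph{Proof of the Erd\H{o}s--Szemer\'edi sunflower conjecture}, arXiv:2610.26686.

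\bibitem[BKLM24a]{CSP6} A. Bhangale, S. Khot, Y. P. Liu and D. Minzer, \emph{On approximability of satisfiable $k$-CSPs: VI}, arXiv:2411.15133.

\bibitem[BKLM24b]{CSP7} A. Bhangale, S. Khot, Y. P. Liu and D. Minzer, \emph{On approximability of satisfiable $k$-CSPs: VII}, arXiv:2411.15136.

\bibitem[BKLM26]{BKLM26} A. Bhangale, S. Khot, Y. P. Liu and D. Minzer, \emph{A counting lemma for somewhat restricted 3-APs}, arXiv:2608.17365.

\bibitem[BL96]{BL} V. Bergelson and A. Leibman, \emph{Polynomial extensions of van der Waerden's and Szemer\'edi's theorems}, J. Amer. Math. Soc. 9 (1996), 725--753.

\bibitem[BM26]{BM} M. Braverman and D. Minzer, \emph{Parallel repetition for $k$-player XOR games}, arXiv:2610.30455.

\bibitem[CFP26]{CFP} D. Conlon, J. Fox and H. T. Pham, \emph{A note on arithmetic progressions with restricted differences}, arXiv:2605.13628.

\bibitem[Cos26]{Cos} S. Costa, \emph{Same-set hitting for three positions}, arXiv:2612.39308.

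\bibitem[Dob79]{Dob} E. Dobrowolski, \emph{On a question of Lehmer and the number of irreducible factors of a polynomial}, Acta Arith. 34 (1979), 391--401.

\bibitem[EWW22]{EWW} R. Eldan, A. Wigderson and P. Wu, \emph{An optimal ``it ain't over till it's over'' theorem}, arXiv:2208.03450.

\bibitem[FBKLS26]{FBKLS} A. Fragkos, A. Burgin, D. Kruzel, M. Lacey and A. Stokolosa, \emph{Reasonable bounds for restricted polynomial progressions in $\F_p^n$}, arXiv:2610.12831.

\bibitem[HHM18]{HHM} J. H\k{a}z{\l}a, T. Holenstein and E. Mossel, \emph{Product space models of correlation: between noise stability and additive combinatorics}, Discrete Anal. (2018), Paper No. 20.

\bibitem[Mar86]{Mar} K. Marton, \emph{A simple proof of the blowing-up lemma}, IEEE Trans. Inform. Theory 32 (1986), 445--446.

\bibitem[Mos10]{Mos} E. Mossel, \emph{Gaussian bounds for noise correlation of functions}, Geom. Funct. Anal. 19 (2010), 1713--1756.

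\bibitem[NS94]{NS} N. Nisan and M. Szegedy, \emph{On the degree of Boolean functions as real polynomials}, Comput. Complexity 4 (1994), 301--313.

\bibitem[ODo14]{OD} R. O'Donnell, \emph{Analysis of Boolean Functions}, Cambridge University Press, 2014.

\bibitem[Pel19]{Pel} S. Peluse, \emph{On the polynomial Szemer\'edi theorem in finite fields}, Duke Math. J. 168 (2019), 749--774.

\end{thebibliography}

\end{document}
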